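\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[hmargin=1.2in,vmargin=1.25in]{geometry}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\sY}{\mathcal{Y}}
\newcommand{\sMbar}{\overline{\mathcal{M}}}
\newcommand{\Gbar}{\overline{G}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\Mor}{\operatorname{Mor}}
\newcommand{\Quot}{\operatorname{Quot}}
\newcommand{\ad}{\operatorname{ad}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
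\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Genus one maps to flag varieties]{Smooth compactifications of the moduli space of genus one maps to flag varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every flag variety $X=G/P$ we construct proper Deligne-Mumford stacks $\sMbar^\nu_{1,n}(X,\beta)$ of genus one maps, depending on a weight $\nu$ of $G$. For large $\nu$ we recover the Kontsevich space. For small $\nu$ all the maps that remain are unobstructed, and the stack is smooth with normal crossings boundary. If the degrees of $\beta$ are at least $\dim G$, it is then irreducible and birational to the space of maps from smooth curves. More generally, for every $\beta$, each irreducible component of the Kontsevich space becomes smooth for a suitable $\nu$. The proofs rest on a genus one substitute for convexity: an obstructed genus one map to $X$ is unstable in the sense of geometric invariant theory.
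\end{abstract}

\maketitle
\def\thepart{\Roman{part}}
\tableofcontents

\section{Introduction}

\subsection{Background}
Let $X=G/P$ be a complex flag variety. Since $T_X$ is globally generated, $H^1(C,f^*T_X)=0$ for every map $f$ from a nodal curve $C$ of genus zero. This property, convexity, makes the Kontsevich space $\sMbar_{0,n}(X,\beta)$ smooth with normal crossings boundary \cite{FP}. That space is also irreducible \cite{KP}. Both statements fail in genus one.

For $X=\PP^r$ there is only one source of trouble. A Gorenstein curve of genus one has a unique minimal subcurve of genus one, which we call its \emph{core}, and a map to $\PP^r$ has $H^1(C,f^*T_{\PP^r})\neq0$ exactly when it contracts the core. Vakil and Zinger \cite{VZ} desingularized the principal component by blowing up loci of such maps. Viscardi \cite{Vi} replaced them by maps from curves with Smyth's elliptic $m$-fold points \cite{S}. His spaces of $m$-stable maps lose their extra components as $m$ grows. They are eventually irreducible, and they are smooth when $d+n\le m\le5$, where $d$ is the degree.

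For other flag varieties, obstructions also occur at maps which contract nothing. Already for a quadric, in large degree, the space $\sM_{1,0}(X,\beta)$ of maps from \emph{smooth} curves is singular, and the space of $m$-stable maps is reducible for every $m$ (Section \ref{sec:example}). A smooth compactification therefore has to omit some maps from smooth curves. In this paper we give a rule for which maps to omit, and a moduli problem which supplies their replacements. Both are uniform in $G$, $P$, $\beta$ and $n$.

\subsection{Statement of the main results}
We take $G$ semisimple of adjoint type, acting faithfully on $X$, and embed $X\subset\PP(V)$ with $V$ an irreducible representation of $G$. For a one-parameter subgroup $\lambda$, let $V^\lambda_{>0}$ be the sum of the eigenspaces of positive weight. Our starting point is the following replacement for convexity.

\begin{theorem}\label{thm:convex}
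Let $C$ be a Gorenstein curve of genus one with core $Z$, and let $f:C\to X$ be a map. Let $\sE$ be either $T_X$ or a non-trivial globally generated irreducible homogeneous bundle. If $H^1(C,f^*\sE)\ne0$, then $f(Z)\subset\PP(V^\lambda_{>0})$ for some one-parameter subgroup $\lambda$ of $G$.
\end{theorem}

The conclusion is a Hilbert-Mumford condition on the core. In Section \ref{sec:polarization} we choose a polarization $H$ on the Kontsevich space for which it implies that $f$ is unstable under $G$. We then remove unstable maps by letting the identification of the target with $X$ degenerate in the wonderful compactification $\Gbar$ of $G$. A regular dominant rational weight $\nu$ determines a polarization $H_\nu$ on $\Gbar$.

\begin{definition}
Let $f$ be a genus one stable map to $X$ and let $a\in\Gbar$. The pair $(f,a)$ is \emph{$\nu$-stable} if it is stable for the action $g(f,a)=(g\circ f,ga)$ and the polarization $H\boxtimes H_\nu$. A \emph{$\nu$-stable map} is such a pair, taken up to the action of $G$.
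\end{definition}

When $a\in G$, this is simply the stable map $a^{-1}\circ f$. Part I is devoted to the following result.

\begin{theorem}\label{thm:construction}
There are finitely many affine hyperplanes, called \emph{walls}, such that for $\nu$ off the walls the $n$-pointed $\nu$-stable maps of class $\beta$ form a proper Deligne-Mumford stack $\sMbar^\nu_{1,n}(X,\beta)$. It has a projective coarse space, an action of $G$, and a perfect obstruction theory of virtual dimension $c_1(\beta)+n$.
\end{theorem}

In Part II we follow these spaces as $\nu$ varies. For $t\gg0$ the stack $\sMbar^{t\nu}_{1,n}(X,\beta)$ is the Kontsevich space (Lemma \ref{lem:extreme}). At the other extreme we obtain our main result. Write $\delta(\beta)$ for the least of the degrees of $\beta$ on the Schubert divisors.

\begin{theorem}\label{thm:main}
Let $\nu$ be sufficiently small and off the walls.
\begin{enumerate}
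\item $\sMbar^\nu_{1,n}(X,\beta)$ is smooth of pure dimension $c_1(\beta)+n$, and $H^1(C,f^*T_X)=0$ at each of its points. It contains the $H$-semistable locus of the Kontsevich space as a dense open substack. The locus where $C$ is singular or $a\notin G$ is a normal crossings divisor.
\item If $\delta(\beta)\ge\dim G$, then $\sMbar^\nu_{1,n}(X,\beta)$ is non-empty and irreducible. It contains all of $\sM_{1,n}(X,\beta)$ except for a closed subset of codimension greater than $\delta(\beta)-2\dim G/B$.
\end{enumerate}
\end{theorem}

Components of the Kontsevich space which consist of unstable maps disappear as $\nu$ shrinks. In low degree this can happen to all of them. However, the same family provides a smooth model of every one.

\begin{theorem}\label{thm:components}
Let $X$, $\beta$ and $n$ be arbitrary.
\begin{enumerate}
\item The instability strata of $\sMbar_{1,n}(X,\beta)$ with respect to $H$ are smooth.
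\item For each irreducible component of $\sMbar_{1,n}(X,\beta)$ there is a weight $\nu$ off the walls for which its birational transform in $\sMbar^\nu_{1,n}(X,\beta)$ is non-empty and smooth.
\end{enumerate}
\end{theorem}

Here strata and components carry their reduced structures. The weight in (2) is read off from the instability type of a general member of the component (Section \ref{sec:remaining}).

\subsection{Outline of the paper}
Section \ref{sec:prelim} collects the invariant theory we use and defines $H$. Theorem \ref{thm:construction} is proved in Section \ref{sec:construction}. In Section \ref{sec:stabilization} we compare $\nu$-stability with the instability of the underlying map. Section \ref{sec:smooth} proves Theorems \ref{thm:convex}, \ref{thm:main}(1) and \ref{thm:components}(1), and Section \ref{sec:components} proves Theorems \ref{thm:main}(2) and \ref{thm:components}(2). Section \ref{sec:example} treats quadrics.

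\subsection{Future directions and related work}

\subsubsection{Desingularization and enumerative geometry}
Our smooth spaces are related to the Kontsevich space by wall-crossing. In general we do not obtain a morphism to it, and the evaluation maps take values in $[X/G]$. So we do not construct a desingularization in the sense of \cite{VZ}, nor do we claim that integrals on our spaces are enumerative. It would be interesting to resolve the birational map explicitly.

\subsubsection{Higher genera}
Theorem \ref{thm:convex} depends on the triviality of $\omega_Z$. In higher genus the dual of an obstruction is a nilpotent Higgs field, and the parabolic subgroup attached to it moves along the curve. For $X=\PP^r$ in genus two, see \cite{HLN,BC}.

\subsubsection{Other compactifications}
We know of no earlier smooth modular compactification in genus one for a general flag variety. The closest constructions are the following.

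\smallskip\noindent(1) \emph{Maps from singular curves} (Viscardi \cite{Vi}). This is the model for the present paper: a family of moduli problems which starts at the Kontsevich space and sheds components. We keep the domain nodal and degenerate the framing of the target.

\smallskip\noindent(2) \emph{Blow-ups} (Vakil and Zinger \cite{VZ}; Ranganathan, Santos-Parker and Wise \cite{RSW}; Zheng \cite{Z}). These treat $\PP^r$ and products of projective spaces. They do map to the Kontsevich space, so for those targets they give more than we do. The blow-ups of Cobos Rabano, Mann, Manolache and Picciotto \cite{CMMP} apply to many more targets, but need not be smooth.

\smallskip\noindent(3) \emph{Logarithmic stable maps and stable quotients} (Kim \cite{Ki}; Marian, Oprea and Pandharipande \cite{MOP}). Both give smooth modular compactifications in genus one for $\PP^r$. We use the second to define $H$.

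\subsubsection{Sources of the method}
Taking a quotient of a product with a compactification of $G$ is the algebraic form of non-abelian symplectic cutting. See Paradan \cite{Pa}, and Martens and Thaddeus \cite{MT} for the history, which goes back to Lerman and Woodward. Lian \cite{Li} has used complete collineations to remove degenerate maps from a fixed curve to $\PP^r$. Our main tool is Kempf's theory of optimal one-parameter subgroups \cite{Ke}. The new points are Theorem \ref{thm:convex} and its refinement along the strata, Lemma \ref{lem:positive}.

For many $X$, irreducibility of the space of maps from an elliptic curve was proved by Perrin \cite{Pe} and by Pasquier and Perrin \cite{PP}, with much better bounds than ours. We borrow Perrin's use of Bott-Samelson varieties. The auxiliary stack $\sY$ of Section \ref{sec:principal} appears, for $P=B$, in \cite{GS,Ca}.

\subsection{Notation}
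We work over $\CC$. Curves are reduced, connected and proper, and genus means arithmetic genus. $\PP(U)$ is the space of lines in $U$. The stack of $n$-pointed nodal curves of genus one is $\fM_{1,n}$.

Fix a maximal torus and a Borel subgroup $T\subset B\subset P$, with Weyl group $W$ and longest element $w_0$. A $W$-invariant rational inner product identifies rational characters with rational cocharacters, for $T$ and hence for every maximal torus. Let $\chi$ be the highest weight of $V$. It is orthogonal to the roots of the Levi subgroup of $P$ and pairs positively with the other positive roots. For $x\in X$, let $\fn_x$ be the Lie algebra of the unipotent radical of the stabilizer $P_x$. The Killing form identifies $T^*_xX$ with $\fn_x\subset\fg$.

Let $\alpha_i$ and $\omega_i$ be the simple roots and fundamental weights, and let $I$ index the simple roots outside the Levi subgroup of $P$. An effective curve class $\gamma$ has degrees $d_i(\gamma)\ge0$ for $i\in I$. We put $|\gamma|=\sum d_i(\gamma)$, $\delta(\gamma)=\min d_i(\gamma)$ and $c_1(\gamma)=\int_\gamma c_1(T_X)$, so that $c_1(\gamma)\ge2|\gamma|$. Throughout, $\beta$ is effective and non-zero, $\sK=\sMbar_{1,n}(X,\beta)$, and $K$ is the coarse space of $\sK$.

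\part{Moduli spaces of $\nu$-stable maps}

\section{Preliminaries}\label{sec:prelim}

\subsection{Instability}
Let $Y$ be a projective $G$-scheme with an ample linearized $\QQ$-line bundle $L$, and embed $Y\subset\PP(U)$ equivariantly by a power $L^k$. For $y\in Y$ and a maximal torus $T'$, let $\Pi_{T'}(y)$ be $1/k$ times the convex hull of the $T'$-weights occurring in a vector over $y$. Only finitely many polytopes $\Pi_T(y)$ occur. For a one-parameter subgroup $\lambda$ of $T'$ put
\[
m_L(y,\lambda)=\min\{(p,\lambda):p\in\Pi_{T'}(y)\}.
\]
This is the weight of $\lambda$ on the fiber of $L^{-1}$ at $\lim_{t\to0}\lambda(t)y$. It is therefore additive in $L$ and compatible with equivariant pullback, and the polytopes add accordingly. The condition $m_L(y,\lambda)>0$ is closed in $y$. The parabolic subgroup $P(\lambda)$ preserves the subspaces $U^\lambda_{\ge j}$, so
\begin{equation}\label{eq:conj}
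m_L(y,p\lambda p^{-1})=m_L(y,\lambda)\qquad\text{for }p\in P(\lambda).
\end{equation}
By the Hilbert-Mumford criterion \cite{MFK}, $y$ is semistable if and only if $0\in\Pi_{T'}(y)$ for all $T'$. It is stable if and only if $0$ is always an interior point, that is, $m_L(y,\lambda)<0$ for all non-trivial $\lambda$. Stable points have finite stabilizers.

Let $b_{T'}(y)$ be the point of $\Pi_{T'}(y)$ nearest to the origin.

\begin{lemma}[Kempf \cite{Ke}]\label{lem:kempf}
Let $y$ be unstable. There is a parabolic subgroup $P(y)$, containing the stabilizer of $y$, such that $\|b_{T'}(y)\|$ is maximal exactly when $T'\subset P(y)$. The primitive one-parameter subgroups positively proportional to these maximal $b_{T'}(y)$ are called \emph{optimal} for $y$. They form one $P(y)$-conjugacy class, each satisfies $P(\lambda)=P(y)$, and each maximal torus of $P(y)$ contains exactly one of them.
\end{lemma}

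For semistable $y$ we set $P(y)=G$. In either case, the points $b_{T'}(y)$ with $T'\subset P(y)$ are conjugate to a single dominant rational weight $b(y)$ of $T$. The \emph{instability strata} are the sets $Y_b=\{y:b(y)=b\}$. Thus $Y_0$ is the semistable locus.

\begin{lemma}[{Hesselink, Kirwan, Ness; see \cite[\S\S12--13]{Kir}}]\label{lem:strata}
There are finitely many non-empty strata. Each is locally closed, and $\|b(y)\|>\|b\|$ for $y\in\overline{Y_b}\setminus Y_b$. Suppose $b\ne0$, let $\lambda$ be the primitive cocharacter of $T$ positively proportional to $b$, and let $Y_b^+\subset Y_b$ be the locus where $\lambda$ is optimal. Then:
\begin{enumerate}
\item $Y_b=G\times_{P(\lambda)}Y_b^+$;
\item $Y_b^+$ is open in $Y\cap\PP(U^\lambda_{\ge j})$, where $j=k(b,\lambda)$;
\item if $y\in Y_b^+$, then $\lim_{t\to0}\lambda(t)y$ lies in $Y_b^+\cap\PP(U^\lambda_j)$.
\end{enumerate}
\end{lemma}

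No smoothness of $Y$ is needed here, since the strata of $Y$ are its intersections with those of $\PP(U)$. We will often use the fact that any two parabolic subgroups contain a common maximal torus.

\subsection{The wonderful compactification}
Let $\nu$ be a regular dominant character of $T$, and $V_\nu$ the irreducible representation with highest weight $\nu$. By \cite{DP}, the closure $\Gbar$ of $G$ in $\PP(\operatorname{End}V_\nu)$ is smooth and independent of $\nu$, and $\Gbar\setminus G$ is a normal crossings divisor. The hyperplane bundles $H_\nu$ satisfy $H_{k\nu}=H_\nu^k$, so we may allow $\nu$ to be rational. Every point of $\Gbar$ has the form $ge_\lambda h$ with $g,h\in G$, where $\lambda$ is a dominant cocharacter and $e_\lambda$ is the projection onto the $\lambda$-eigenspace of highest weight. This point lies in $G$ exactly when $\lambda$ is trivial.

We let $G$ act by left multiplication and write $m_\nu$ for $m_{H_\nu}$. Let $\Delta_\nu$ be the convex hull of $W\nu$. The origin is an interior point of $\Delta_\nu$.

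\begin{lemma}\label{lem:wonderful}
Let $a\in\Gbar$.
\begin{enumerate}
\item $\Pi_T(a)\subset\Delta_\nu$, with equality if $a\in G$.
\item If $a\notin G$, then $a$ is unstable.
\item If a subtorus $T_0\subset T$ fixes $a$, then it acts on the fiber of $H_\nu^{-1}$ at $a$ by $w\nu|_{T_0}$ for some $w\in W$.
\end{enumerate}
\end{lemma}

\begin{proof}
The weights of $a$ are the weights occurring in its image, which gives (1). For (2), we have $m_\nu(ge_\lambda h,g\lambda g^{-1})=(\nu,\lambda)>0$.

For (3), the connected component of $\Gbar^{T_0}$ through $a$ is preserved by $T\times G$, and so contains a point $a'$ fixed by $T\times B$. Being fixed by $B$ on the right, $a'$ has rank one. Writing $a'=ge_\lambda h$, we see that its image is a translate of the highest weight line. This line is fixed by $T$, so its weight is some $w\nu$. The character of $T_0$ is constant along the component.
\end{proof}

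\subsection{A polarization of the Kontsevich space}\label{sec:polarization}
Let $d$ be the degree of $\beta$ in $\PP(V)$. An unmarked genus one \emph{stable quotient} with target $\PP(V)$ consists of a smooth genus one curve or a cycle of rational curves $E$, an ample line bundle $N$ of degree $d$, and a map $N^{-1}\to V\otimes\sO_E$ which vanishes only at finitely many smooth points. We use three facts about their moduli stack $\overline{\mathcal Q}_1(\PP(V),d)$.
\begin{itemize}
\item It is a smooth, proper, irreducible Deligne-Mumford stack, for any non-zero vector space $V$ \cite[Theorem 1, Proposition 1]{MOP}.
\item Its coarse space $Q$ is projective \cite{Co}.
\item There is a morphism $\sMbar_{1,0}(\PP(V),d)\to\overline{\mathcal Q}_1(\PP(V),d)$ which keeps the map on the core and replaces each rational tail by a base point \cite[\S5.2]{MOP}.
\end{itemize}
Forgetting the markings first, we get a $G$-equivariant morphism $c:K\to Q$. Fix ample $G$-linearized line bundles $L$ on $Q$ and $A$ on $K$. The first exists because $Q$ is normal. For the second, the ample bundle of \cite[\S4.3]{FP} is the determinant of a direct image from the universal curve, and so is naturally linearized.

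\begin{definition}
A map from an irreducible curve to $X$ is \emph{degenerate} if its image lies in a hyperplane of $\PP(V)$ preserved by some Borel subgroup.
\end{definition}

The $B$-stable hyperplane cuts out the complement of the open $B$-orbit in $X$. So a map is degenerate exactly when its image lies in a translate of a proper Schubert variety. If $\lambda$ is non-trivial, then $V^\lambda_{\ge0}$ is a proper subspace preserved by a Borel subgroup. Hence \emph{every map from an irreducible curve into $X\cap\PP(V^\lambda_{\ge0})$ is degenerate}.

\begin{lemma}\label{lem:core}
Let $f\in\sK$ have core $Z$.
\begin{enumerate}
\item If $f(Z)\subset\PP(V^\lambda_{>0})$, then $m_L(c(f),\lambda)>0$.
\item If $Z$ is smooth and $f|_Z$ is non-degenerate, then $c(f)$ is stable.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a smooth $E$ and a line bundle $N$ of degree $d$. The equivariant morphism $\PP(V\otimes H^0(N))\to Q$ is finite, because only finitely many automorphisms of $E$ preserve $N$. So $L$ pulls back to $\sO(k)$ with $k>0$, and this bundle has only one linearization since $G$ is semisimple. Thus, for a stable quotient $q$ on a smooth curve, $m_L(q,\lambda)$ is a positive multiple of the largest $j$ such that $q$ factors through $V^\lambda_{\ge j}\otimes\sO_E$. This proves (2).

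It also shows that $m_L(\,\cdot\,,\lambda)>0$ on the open substack of $\overline{\mathcal Q}_1(\PP(V^\lambda_{>0}),d)$ where the curve is smooth. That substack is dense and the condition is closed, so it holds on the whole stack. This proves (1).
\end{proof}

\begin{lemma}\label{lem:H}
For sufficiently small rational $\epsilon>0$, the ample $\QQ$-line bundle $H=c^*L\otimes A^\epsilon$ has the following properties.
\begin{enumerate}
\item If $c(f)$ is stable, then so is $f$. If $c(f)$ is unstable, then so is $f$.
\item If $\eta$ is optimal for some unstable point of $\PP(\fg)$ and $m_L(c(f),\eta)>0$, then $m_H(f,\eta)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $m_H(f,\lambda)=m_L(c(f),\lambda)+\epsilon\,m_A(f,\lambda)$. The polytopes for $H$ therefore have the form $\Pi+\epsilon\Pi'$, with $\Pi$ and $\Pi'$ taken from finite lists. For small $\epsilon$, an origin interior to $\Pi$ stays interior and an origin outside $\Pi$ stays outside. This gives (1). The subgroups $\eta$ in (2) lie in finitely many conjugacy classes, so $m_A(f,\eta)$ is bounded, whereas $m_L(c(f),\eta)$ is an integer.
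\end{proof}

We fix such an $H$ from now on. The weight $b(f)$ is always taken with respect to $H$. We write $\sK_0\subset\sK$ for the open substack of semistable maps. For $b\neq0$, we write $\sK_b$ and $\sK_b^+$ for the reduced substacks lying over $K_b$ and $K_b^+$.

\section{Construction of $\sMbar^\nu_{1,n}(X,\beta)$}\label{sec:construction}

\subsection{Definition of the moduli problem}
Let $\nu$ be a regular dominant rational weight. A \emph{family of $\nu$-stable maps} over a scheme $S$ consists of
\begin{enumerate}
\item a principal $G$-bundle $\sP\to S$;
\item a family of $n$-pointed genus one stable maps $f$ of class $\beta$ to the fibers of $\sP\times_GX\to S$;
\item a section $a$ of $\sP\times_G\Gbar\to S$.
\end{enumerate}
We require that at each geometric point, after trivializing $\sP$,
\begin{equation}\label{eq:stable}
m_H(f,\lambda)+m_\nu(a,\lambda)<0\quad\text{for every non-trivial }\lambda.
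\end{equation}
If the weak inequalities hold, we call $(f,a)$ \emph{$\nu$-semistable}.

The data (1)--(3) are the objects of the quotient stack $[(\sK\times\Gbar)/G]$, and \eqref{eq:stable} defines an open substack, which is $\sMbar^\nu_{1,n}(X,\beta)$. The locus $a\in G$ in the quotient stack is identified with $\sK$ by $(f,a)\mapsto a^{-1}\circ f$. Right multiplication on $\Gbar$ gives an action of $G$ which preserves \eqref{eq:stable} and extends the action on $\sK$.

\subsection{Properness}

\begin{proof}[Proof of Theorem \ref{thm:construction}]
Suppose that some point of $K\times\Gbar$ is $\nu$-semistable but not $\nu$-stable. Then some semistable point $(f,a)$ is fixed by a non-trivial one-parameter subgroup, which we may take to lie in $T$. Let $T_0$ be the identity component of the stabilizer of $(f,a)$ in $T$, and let $\theta$ be its character on the fiber of $H^{-1}$ at $f$. By semistability $T_0$ acts trivially on the fiber of $H\boxtimes H_\nu$. Lemma \ref{lem:wonderful}(3) now gives
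\[
w\nu|_{T_0}=-\theta\qquad\text{for some }w\in W.
\]
This confines $\nu$ to a proper affine subspace. The action of $T$ on $K\times\Gbar$ has finitely many stabilizers, and the fixed locus of each has finitely many components. So the triples $(T_0,\theta,w)$ lie in a finite set independent of $\nu$. For each triple we choose an affine hyperplane containing the corresponding subspace. These are the walls.

Off the walls, semistability and stability agree. By \cite{MFK}, $G$ then acts properly on $(K\times\Gbar)^s$ with a projective geometric quotient, and $[(K\times\Gbar)^s/G]$ is a proper Deligne-Mumford stack. The morphism
\[
\sMbar^\nu_{1,n}(X,\beta)\longrightarrow[(K\times\Gbar)^s/G]
\]
is, locally in the smooth topology, a base change of $\sK\to K$. Hence its source is a proper Deligne-Mumford stack with the same coarse space.

Finally, $[\Gbar/G]$ is a smooth stack of dimension zero carrying a bundle with fiber $X$. Our stack is open in the stack of stable maps to the fibers of this bundle. It therefore has the usual perfect obstruction theory relative to
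\begin{equation}\label{eq:forget}
\sMbar^\nu_{1,n}(X,\beta)\longrightarrow\fM_{1,n}\times[\Gbar/G],
\end{equation}
with deformations $H^0(C,f^*T_X)$ and obstructions $H^1(C,f^*T_X)$. By Riemann-Roch the virtual dimension is $c_1(\beta)+n$.
\end{proof}

\part{Geometric properties}

\section{Stabilization}\label{sec:stabilization}
The weight $\nu$ bounds how unstable the underlying map may be.

\begin{lemma}\label{lem:bound}
Let $f\in\sK$ and $a\in\Gbar$.
\begin{enumerate}
\item If $(f,a)$ is $\nu$-semistable, then $\|b(f)\|\le\|\nu\|$.
\item If $a\in G$ and $-b(f)$ is an interior point of $\Delta_\nu$, then $(f,a)$ is $\nu$-stable.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), we have $0\in\Pi_{T'}(f)+\Pi_{T'}(a)$ for every $T'$, and $\Pi_{T'}(a)$ lies in the ball of radius $\|\nu\|$. So $\|b_{T'}(f)\|\le\|\nu\|$.

For (2), let $\lambda$ be non-trivial and choose a maximal torus $T'\subset P(\lambda)\cap P(f)$. By \eqref{eq:conj} we may assume that $\lambda$ lies in $T'$, and after translating by $G$ that $T'=T$. Then $b_T(f)\in Wb(f)$, so $-b_T(f)$ is interior to $\Delta_\nu=\Pi_T(a)$. Thus
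\[
m_\nu(a,\lambda)<-(b_T(f),\lambda)\le-m_H(f,\lambda).\qedhere
\]
\end{proof}

We call $\nu$ \emph{small} if $\|\nu\|<\|b(f)\|$ for every unstable $f\in\sK$. There are finitely many strata, so this holds for all $\nu$ near the origin.

\begin{lemma}\label{lem:extreme}
For any $\nu$ and all $t\gg0$ we have $\sMbar^{t\nu}_{1,n}(X,\beta)=\sK$. If $\nu$ is small, there are open immersions
\[
\sK_0\subset\sMbar^\nu_{1,n}(X,\beta)\subset[(\sK_0\times\Gbar)/G].
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:wonderful}, the points of $G$ are stable in $\Gbar$ and all other points are unstable. The polytopes of $(f,a)$ for the weight $t\nu$ are $t(\Pi_{T'}(a)+t^{-1}\Pi_{T'}(f))$. As in Lemma \ref{lem:H}(1), for $t\gg0$ the pair is stable exactly when $a\in G$. The second assertion follows from Lemma \ref{lem:bound}.
\end{proof}

\section{Smoothness}\label{sec:smooth}

\subsection{Convexity in genus one}
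Let $\sE$ be as in Theorem \ref{thm:convex}, and let $\sF=\sE^*$. Then $\sF$ is a homogeneous subbundle of a trivial bundle $U\otimes\sO_X$, where $G$ acts on $\PP(U)$, and
\begin{equation}\label{eq:positive}
(\theta,\chi)>0\quad\text{for every weight $\theta$ of $T$ on the fiber of $\sF$ at the base point.}
\end{equation}
Indeed, for $\sE=T_X$ we take $U=\fg$ and $\sF_x=\fn_x$. In the other case $U=H^0(\sE)^*$ is a non-trivial irreducible representation of the simply connected cover of $G$. The fiber of $\sF$ is generated by its highest weight vector under the Levi subgroup. So every $(\theta,\chi)$ equals the product of $\chi$ with this highest weight. That product is positive, since both weights are dominant and $\chi$ is non-zero on every simple factor.

\begin{lemma}\label{lem:duality}
For $f:C\to X$ as in Theorem \ref{thm:convex}, there is a natural isomorphism
\[
H^1(C,f^*\sE)^*\cong\Bigl(\,\bigcap_{z\in Z}\sF_{f(z)}\Bigr)\otimes H^1(C,\sO_C)^*.
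\]
\end{lemma}

\begin{proof}
By \cite[Lemmas 3.1 and 3.3]{S}, $\omega_Z$ is trivial, and $C$ is obtained from $Z$ by attaching genus zero curves $R_i$, each at a single node $q_i$. Since $f^*\sE$ is globally generated and $H^1(\sO_{R_i}(-q_i))=0$, we have $H^1(R_i,f^*\sE(-q_i))=0$. So $H^1(C,f^*\sE)=H^1(Z,f^*\sE)$, and likewise for $\sO_C$. By Serre duality the dual of this group is
\[
H^0(Z,f^*\sF\otimes\omega_Z)\subset U\otimes H^0(Z,\omega_Z).
\]
Since $Z$ is reduced and $\omega_Z$ is trivial, a vector of $U$ gives an element of this subspace exactly when it lies in every $\sF_{f(z)}$.
\end{proof}

For $\sE=T_X$ we write
\[
\fo_f=\bigcap_{z\in Z}\fn_{f(z)}\subset\fg.
\]
Thus $f$ has a non-zero obstruction space exactly when its core maps into a generalized Springer fiber $\{x:\xi\in\fn_x\}$ with $\xi\ne0$. The next lemma shows that a single one-parameter subgroup destabilizes every point of such a fiber.

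\begin{lemma}\label{lem:uniform}
Let $u\in U$ be non-zero, and suppose that $X_u=\{x\in X:u\in\sF_x\}$ is non-empty. Then $[u]\in\PP(U)$ is unstable, and $X_u\subset\PP(V^\eta_{>0})$ for every $\eta$ which is optimal for $[u]$.
\end{lemma}

\begin{proof}
Let $x\in X_u$, and choose a maximal torus $T'\subset P_x\cap P([u])$. Let $\chi_x$ be the weight of $T'$ on the line $x\subset V$. The pair $(x,T')$ is conjugate to the base point together with $T$. So by \eqref{eq:positive}, every $T'$-weight occurring in $u$ pairs positively with $\chi_x$. Since $b_{T'}([u])$ is a convex combination of these weights,
\[
(b_{T'}([u]),\chi_x)>0.
\]
In particular $b_{T'}([u])\ne0$, and $[u]$ is unstable. The optimal subgroup $\eta'$ in $T'$ is a positive multiple of $b_{T'}([u])$, so
\[
m_{\sO(1)}(x,\eta')=(\chi_x,\eta')>0.
\]
Any optimal $\eta$ is conjugate to $\eta'$ under $P(\eta')$. By \eqref{eq:conj} we get $m_{\sO(1)}(x,\eta)>0$, which says that $x\in\PP(V^\eta_{>0})$.
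\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:convex}]
By Lemma \ref{lem:duality}, $f(Z)\subset X_u$ for some $u\neq0$. Apply Lemma \ref{lem:uniform}.
\end{proof}

\begin{corollary}\label{cor:unobstructed}
If $f\in\sK_0$, then $H^1(C,f^*\sE)=0$.
\end{corollary}

\begin{proof}
Otherwise $c(f)$ is unstable, by Theorem \ref{thm:convex} and Lemma \ref{lem:core}(1). Then $f$ is unstable by Lemma \ref{lem:H}(1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
By Lemma \ref{lem:extreme} and Corollary \ref{cor:unobstructed}, $H^1(C,f^*T_X)=0$ at every point. So \eqref{eq:forget} is smooth of relative dimension $c_1(\beta)$. Its target is smooth of dimension $n$. The singular curves and the boundary of $\Gbar$ together form a normal crossings divisor in the target, and this property is preserved by smooth pullback. Finally, $\sK_0$ is dense because $G$ is dense in $\Gbar$.
\end{proof}

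\subsection{The unstable strata}
Unstable maps may be obstructed. We now show that the obstructions only affect directions transverse to the strata.

\begin{lemma}\label{lem:positive}
Let $f\in K$ be unstable, and let $\lambda$ be an optimal subgroup for $f$ which fixes $f$. Then all weights of $\lambda$ on $\fo_f$ are positive.
\end{lemma}

\begin{proof}
Since $\lambda$ preserves $f(Z)$, it preserves $\fo_f$. Let $\xi\in\fo_f$ be an eigenvector of weight $e$. By Lemma \ref{lem:uniform}, $[\xi]\in\PP(\fg)$ is unstable. It is fixed by $\lambda$, so $\lambda$ lies in a maximal torus $T'\subset P([\xi])$. Let $\eta$ be the optimal subgroup for $[\xi]$ in $T'$. All $T'$-weights of $\xi$ pair with $\lambda$ to give $e$. Hence $(b_{T'}([\xi]),\lambda)=e$, and $(\eta,\lambda)$ has the same sign as $e$.

On the other hand, $f(Z)\subset\PP(V^\eta_{>0})$ by Lemma \ref{lem:uniform}. Lemmas \ref{lem:core}(1) and \ref{lem:H}(2) give
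\[
0<m_H(f,\eta)\le(b_{T'}(f),\eta).
\]
Now $T'\subset P(\lambda)=P(f)$, and $\lambda$ is the optimal subgroup for $f$ in $T'$. So $b_{T'}(f)$ is a positive multiple of $\lambda$. Therefore $(\lambda,\eta)>0$, and $e>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:components}(1)]
The stratum $\sK_0$ is smooth by Corollary \ref{cor:unobstructed}. Let $b\ne0$, and use the notation of Lemma \ref{lem:strata} for an embedding $K\subset\PP(U)$ given by a power of $H$. By part (1) of that lemma it suffices to prove that $\sK_b^+$ is smooth. Its singular locus is closed and preserved by $\lambda$. By part (3), it is enough to prove smoothness at a point $f$ fixed by $\lambda$.

After replacing $\lambda$ by a multiple, $\sK$ has a $\Gm$-equivariant affine \'etale chart with a fixed point over $f$ \cite[Theorem 1.1 and \S4.1]{AHR}. Choose a minimal presentation of the completed local ring,
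\[
\widehat\sO=\CC[[x_1,\dots,x_s]]/\mathfrak a,
\]
in which the $x_i$ are eigenvectors, and let $\mathfrak m=(x_1,\dots,x_s)$. The obstruction theory of $\sK$ is equivariant \cite{GP}, and its obstruction space at $f$ is a quotient of $H^1(C,f^*T_X)$. So the representation $\mathfrak a/\mathfrak{ma}$ is a subquotient of
\[
H^1(C,f^*T_X)^*=\fo_f\otimes H^1(C,\sO_C)^*.
\]
The group $\Gm$ may act non-trivially on $C$. However, it acts trivially on $\operatorname{Pic}^0(C)$, which is $\Gm$ or an elliptic curve, and hence on its Lie algebra $H^1(C,\sO_C)$. By Lemma \ref{lem:positive}, $\mathfrak a$ is therefore generated by eigenvectors of positive weight.

Let $J$ be the ideal generated by those $x_i$ which have positive weight. Every monomial of positive weight lies in $J$. So $\mathfrak a\subset J$, and $\widehat\sO/J\widehat\sO$ is a power series ring.

It remains to see that $J$ defines $\sK_b^+$. We have $f\in\PP(U^\lambda_j)$. Choose affine coordinates on $\PP(U)$ which are centered at $f$ and are eigenvectors for $\lambda$. Those of positive weight are the equations of $\PP(U^\lambda_{\ge j})$. Let $J'\subset\widehat\sO$ be the ideal they generate. By Lemma \ref{lem:strata}(2), $J'$ defines $\sK_b^+$ set-theoretically near $f$, and we have $J'\subset J\widehat\sO$. The chart is quasi-finite over $\PP(U)$, so $\widehat\sO/J'$ is a finite module over a power series ring in variables of non-positive weight. The weights of its eigenvectors are thus bounded above, and each $x_i$ of positive weight is nilpotent in it. Hence the radical of $J'$ is $J\widehat\sO$, and $\sK_b^+$ is smooth at $f$.
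\end{proof}

\section{Irreducible components}\label{sec:components}

\subsection{The principal component}\label{sec:principal}
In this subsection $E$ is a smooth curve of genus one and $N=\dim G/B$. Note that $\dim G\ge2N+1$.

\begin{lemma}\label{lem:dimension}
For any effective class $\gamma$, the degenerate maps in $\Mor_\gamma(E,X)$ form a locus of dimension at most $c_1(\gamma)-\delta(\gamma)+2N-1$.
\end{lemma}

\begin{proof}
The Borel subgroups form a family of dimension $N$. So it suffices to prove the bound $c_1(\gamma)-\delta(\gamma)+N-1$ for an irreducible family $F$ of maps sending the generic point of $E$ into a fixed non-open cell $BwP/P$. Take $w$ of maximal length in its coset. Then $w\neq w_0$, so $w\alpha_i>0$ for some $i$, and maximality forces $i\in I$.

The fibration $G/B\to X$ is Zariski locally trivial, and $BwB/B$ is open in the preimage of $BwP/P$ and surjects onto it. So every member of $F$ lifts to a map $\tilde f:E\to G/B$ whose generic point lies in $BwB/B$. Choose an irreducible component $F'$ of the space of such lifts which dominates $F$. The lifts of a given map have dimension at least $\deg\tilde f^*T_{G/B}-c_1(\gamma)$ at $\tilde f$, by deformation theory and Riemann-Roch. It is therefore enough to show that
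\begin{equation}\label{eq:Fprime}
\dim F'\le\deg\tilde f^*T_{G/B}-d_i(\gamma)+N-1.
\end{equation}

Let $\Sigma\to\overline{BwB/B}$ be a Bott-Samelson resolution. It is an isomorphism over the cell, and the complement of the cell in $\Sigma$ is a union of divisors $D_\alpha$, indexed by the positive roots $\alpha$ with $w\alpha<0$. By \cite{De} and \cite[Proposition 2.2.2]{BK}, the line bundle of a dominant weight $\omega$ pulls back to $\sum\langle\omega,\alpha^\vee\rangle D_\alpha$, and
\[
c_1(T_\Sigma)=\sum(1+\langle\rho,\alpha^\vee\rangle)D_\alpha,
\]
where $\rho$ is the sum of the fundamental weights. Each $\tilde f\in F'$ lifts to a map $h:E\to\Sigma$, and $n_\alpha=\deg h^*D_\alpha\ge0$. Since $c_1(T_{G/B})$ corresponds to $2\rho$,
\[
\deg\tilde f^*T_{G/B}-\deg h^*T_\Sigma=\sum n_\alpha(\langle\rho,\alpha^\vee\rangle-1)\ge\sum n_\alpha\langle\omega_i,\alpha^\vee\rangle=d_i(\gamma).
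\]
The inequality holds because $\alpha\ne\alpha_i$, so that $\alpha^\vee$ involves some other simple coroot.

The Lie algebra of $B$ generates $h^*T_\Sigma$ at the generic point of $E$. Hence $h^1(h^*T_\Sigma)\le\dim\Sigma\le N-1$, and $h^0(h^*T_\Sigma)\le\deg h^*T_\Sigma+N-1$. This bounds the dimension of the family of maps $h$ and proves \eqref{eq:Fprime}.
\end{proof}

We need Grothendieck's connectedness theorem \cite[XIII, Theorem 2.1]{SGA2}. It says that if $R$ is a complete local domain of dimension $e$ and $t_1,\dots,t_s$ lie in its maximal ideal, then $\operatorname{Spec}R/(t_1,\dots,t_s)$ cannot be disconnected by removing a closed subset of dimension less than $e-s-1$.

\begin{lemma}\label{lem:irreducible}
If $\delta(\beta)\ge\dim G$, then $\Mor_\beta(E,X)$ is non-empty and irreducible of dimension $c_1(\beta)$, and its general member is non-degenerate.
\end{lemma}

\begin{proof}
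\textbf{Step 1:} \emph{Deform the target.} Choose a smooth pointed variety $(S,0)$ and a $G$-bundle $\sP$ on $E\times S$, trivial over $0$, whose Kodaira-Spencer maps $T_sS\to H^1(E,\ad\sP_s)$ are all surjective. Let $\sY\to S$ be the stack of unmarked genus one stable maps to the fibers of $\sP/P\to S$ which have degree one over $E$ and degrees $d_i(\beta)$. It is proper over $S$. Each domain $C$ is a copy of $E$ with rational trees attached.

Nodal genus one curves with a degree one map to $E$ form a smooth stack $\fM_E$, in which $E$ itself is a dense open point. The obstruction space of $\sY\to\fM_E\times S$ is $H^1$ of the pullback of the relative tangent bundle of $\sP/P\to E\times S$. This is a quotient of $H^1(C,\ad\sP_s)=H^1(E,\ad\sP_s)$, so $T_sS$ surjects onto it. Thus $\sY\to\fM_E$ is smooth. In particular $\sY$ is smooth of pure dimension $c_1(\beta)+\dim S$, and the locus $C=E$ is dense.

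\smallskip\noindent\textbf{Step 2:} \emph{The fiber $\sY_0$ is non-empty and connected.} This fiber is the space of stable maps to $E\times X$ of class $(1,\beta)$. Each connected component contains a $B$-fixed point, and at such a point the map $E\to X$ is constant. Letting the attaching points of the trees collide, we reach a map with a single tree. These last maps are parametrized by $E\times\sMbar_{0,1}(X,\beta)$, which is non-empty and connected \cite{KP}.

\smallskip\noindent\textbf{Step 3:} \emph{Contract the trees.} The universal curve maps to the smooth stack $E\times\sY$, isomorphically outside a subset of codimension two. So the pullback of $\sO(-1)$, with its map to $\sP\times_GV$, extends to a line bundle and a map on all of $E\times\sY$. The map is non-zero on each fiber $E$, and so defines a morphism from $\sY$ to the relative Quot scheme of $\sP\times_GV$. This morphism is injective on the locus $C=E$. Let
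\[
\sY\to Y'\to\Quot
\]
be its Stein factorization. Then $Y'$ is normal of pure dimension $c_1(\beta)+\dim S$. Its fiber $Y'_0$ is non-empty, connected, and locally cut out by $\dim S$ equations.

Let $D\subset Y_0'$ be the closed subset where the map $E\to X$ is degenerate. If this map has class $\gamma$, there are at most $|\beta-\gamma|$ trees. The map and the attaching points determine the point of $\Quot$ up to finitely many choices. By Lemma \ref{lem:dimension}, this part of $D$ has dimension at most
\[
c_1(\gamma)-\delta(\gamma)+2N-1+|\beta-\gamma|\le c_1(\beta)-\delta(\beta)+2N-1\le c_1(\beta)-2.
\]
Here we used $c_1(\beta-\gamma)\ge2|\beta-\gamma|$ and $\delta(\gamma)\ge\delta(\beta)-|\beta-\gamma|$.

\smallskip\noindent\textbf{Step 4:} \emph{Remove the degenerate maps.} Every component of $Y'_0$ has dimension at least $c_1(\beta)$, so $Y'_0\setminus D$ is dense in $Y_0'$. Suppose it were a disjoint union of two non-empty open sets. Their closures would cover $Y_0'$, so they would meet, and only along $D$. This contradicts Grothendieck's theorem for the completed local ring of $Y'$ at a point of their intersection, which is a domain by normality.

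So $Y_0'\setminus D$ is connected. Its preimage in $\sY_0$ is connected too, since $\sY\to Y'$ is proper with connected fibers. By Theorem \ref{thm:convex} this preimage is smooth over $\fM_E$. It is therefore irreducible, and the non-degenerate maps in $\Mor_\beta(E,X)$ form a dense open subset of it, of dimension $c_1(\beta)$. Finally, every component of $\Mor_\beta(E,X)$ has dimension at least $c_1(\beta)$, so none consists of degenerate maps.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
Let $\mathcal U=\sK_0\cap\sM_{1,n}(X,\beta)$. By Lemmas \ref{lem:core}(2) and \ref{lem:H}(1), $\mathcal U$ contains all non-degenerate maps from smooth curves. It is smooth over the irreducible stack of smooth $n$-pointed genus one curves. By Lemma \ref{lem:irreducible}, the fibers are non-empty open subsets of the irreducible schemes $\Mor_\beta(E,X)$. So $\mathcal U$ is non-empty and irreducible. It is dense in $\sMbar^\nu_{1,n}(X,\beta)$ by part (1) of the theorem. By Lemma \ref{lem:dimension}, its complement in $\sM_{1,n}(X,\beta)$ has codimension at least $\delta(\beta)-2N+1$.
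\end{proof}

\subsection{The remaining components}\label{sec:remaining}
Now let $\beta$ be arbitrary, and let $\sS$ be any irreducible component of $\sK$ with its reduced structure. It is preserved by $G$. Define
\[
\sS^\nu=[(\sS\times\Gbar)/G]\cap\sMbar^\nu_{1,n}(X,\beta).
\]
The non-empty $\sS^\nu$ are exactly the irreducible components of $\sMbar^\nu_{1,n}(X,\beta)$, and each is birational to the corresponding $\sS$. Let $b$ be the value of $b(f)$ at a general point of $\sS$. The following is the precise form of Theorem \ref{thm:components}(2).

\begin{theorem}
If $\|\nu\|<\|b\|$, then $\sS^\nu$ is empty. If $\nu=-w_0b+\nu'$ is off the walls, where $\nu'$ is regular dominant and sufficiently close to $0$, then $\sS^\nu$ is a smooth proper Deligne-Mumford stack containing $\sS\cap\sK_b$ as a dense open substack.
\end{theorem}

\begin{proof}
Since $\sS$ lies in the closure of $\sK_b$, Lemma \ref{lem:strata} shows that $\sS\cap\sK_b$ is open in $\sS$ and that $\|b(f)\|>\|b\|$ on its complement. The first assertion now follows from Lemma \ref{lem:bound}(1).

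As $\sS$ is an irreducible component of $\sK$, the intersection $\sS\cap\sK_b$ is an irreducible component of $\sK_b$. It is therefore smooth, by Theorem \ref{thm:components}(1). For $\nu'$ close to $0$, the norm $\|\nu\|$ is less than each of the finitely many values of $\|b(f)\|$ which exceed $\|b\|$. By Lemma \ref{lem:bound}(1), $\sS^\nu$ is then open in the smooth stack $[((\sS\cap\sK_b)\times\Gbar)/G]$. It is proper by Theorem \ref{thm:construction}.

Finally, $-w_0b$ is dominant, so $\Delta_\nu$ is the sum of $\Delta_{\nu'}$ and the convex hull of $W(-b)$. It thus contains $-b$ in its interior. By Lemma \ref{lem:bound}(2), $\sS^\nu$ contains $\sS\cap\sK_b$.
\end{proof}

\section{An example: quadrics}\label{sec:example}
Let $X\subset\PP^{k+1}$ be a smooth quadric of dimension $k\ge3$, and let $\beta$ be $d$ times the class of a line, with $d\ge\dim G$. Here $\fg=\Lambda^2\CC^{k+2}$ and $\fn_x=x\wedge x^\perp$. For $x\ne y$, the intersection $\fn_x\cap\fn_y$ is spanned by $x\wedge y$ if the line $\overline{xy}$ lies on $X$, and is zero otherwise. Lemma \ref{lem:duality} gives
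\[
h^1(C,f^*T_X)=\begin{cases}k&\text{if $f(Z)$ is a point,}\\1&\text{if $f(Z)$ is a line,}\\0&\text{otherwise.}\end{cases}
\]
The second case has no analogue for projective space. It has two consequences.

\smallskip\noindent\emph{The space of maps from smooth curves is singular.} By Section \ref{sec:principal}, $\sM_{1,0}(X,\beta)$ is irreducible of dimension $kd$. Let $f:E\to\ell$ be a degree $d$ cover of a line. The map $H^1(T_E)\to H^1(f^*T_X)$ factors through $H^1(f^*T_\ell)=0$, so the tangent space at $f$ has dimension $kd+1$. Hence no smooth stack contains all of $\sM_{1,0}(X,\beta)$ as an open substack.

\smallskip\noindent\emph{The spaces of $m$-stable maps are reducible.} Consider the maps whose core is smooth and doubly covers a line, with one smooth rational tail of degree $d-2$. There are $2k-3$ parameters for the line, $4$ for the cover, $1$ for the attaching point and $k(d-2)-2$ for the tail. The total is $kd$, so this family is not contained in the boundary of the principal component. These maps are nodal and contract no component, so they are $m$-stable in the sense of \cite{Vi} for every $m$.

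\smallskip
In both cases the core lies on a line $\overline{xy}\subset X$. Let $\lambda$ act on $\CC^{k+2}$ with weight $1$ on the span of $x$ and $y$, weight $-1$ on a dual isotropic plane, and weight $0$ on the orthogonal complement of the two planes. Then $\lambda$ destabilizes the core, as predicted by Theorem \ref{thm:convex}. For small $\nu$ both families are therefore absent, along with the maps which contract the core. If $\nu$ is also off the walls, $\sMbar^\nu_{1,0}(X,\beta)$ is a smooth, proper, irreducible Deligne-Mumford stack of dimension $kd$.

\end{document}
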